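\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand\be{\beta}
\newcommand\ga{\gamma}
\newcommand\ka{\kappa}
\newcommand\ze{\zeta}
\newcommand\La{\Lambda}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\E{\mathbf E}
\newcommand\PP{\mathbf P}
\newcommand\X{\mathcal X}
\newcommand\K{\mathcal K}
\newcommand\Z{\mathcal Z}
\newcommand\cL{\mathcal L}
\newcommand\dd{\,\mathrm d}
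\DeclareMathOperator\tr{tr}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}

\begin{document}

\title[Conditional Laws of the Stochastic Airy Operator]{Conditional Laws and Gibbs Uniqueness for the Stochastic Airy Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the conditional law of the eigenvalues of the stochastic Airy operator in a Borel set, given the eigenvalues outside that set. The result covers every $\be>0$, Dirichlet and Robin boundary conditions, and the multivariate operator. The number of eigenvalues inside is always determined, and when it is finite their positions have an explicit, almost everywhere positive density. This answers the tolerance question of Gaudreau Lamarre, Ghosal, Li and Liao. We also prove the converse: every point process with these conditional laws is the spectrum shifted by an independent constant. It follows that the spectrum is tail trivial, and that the edge loop equations characterize the Airy-$\be$ process for all $\be>0$, as conjectured by Bourgade and Huang.
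\end{abstract}

\maketitle

\section{Introduction}

The stochastic Airy operator is the random Schr\"odinger operator
\begin{equation}\label{eq:SAO}
H_\be=-\frac{\mathrm d^2}{\mathrm dx^2}+x+\frac2{\sqrt\be}\,\xi(x)
\end{equation}
on the half line, where $\be>0$ and $\xi$ is white noise. With the Dirichlet condition at the origin, its spectrum is the Airy-$\be$ process, the soft-edge limit of the Gaussian $\be$-ensemble \cite{RRV}. A Robin condition corresponds to a critical spike of rank one \cite{BV1}, and a matrix-valued version of \eqref{eq:SAO} corresponds to spikes of higher rank \cite{BV2}.

Gaudreau Lamarre, Ghosal, Li and Liao \cite{GGLL} proved that the spectrum of $H_\be$ is number rigid in the sense of Ghosh and Peres \cite{GP}: if a Borel set $B$ is bounded above, then the eigenvalues outside $B$ determine how many lie in $B$. They asked what can be said about the positions of these eigenvalues \cite[Problem 1.3]{GGLL}. In particular, is the spectrum \emph{tolerant}, meaning that the conditional law of the positions is equivalent to Lebesgue measure?

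We answer this for all of the operators above by computing the conditional law (Theorem \ref{thm:main}). In the Dirichlet case it is a log-gas in the field of the outside eigenvalues. Other boundary conditions add a many-body factor, given by a contour integral. We then show that these conditional laws determine the spectrum up to translation (Theorem \ref{thm:gibbs}). In the language of statistical mechanics, we find all solutions of the Dobrushin--Lanford--Ruelle (DLR) equations at the soft edge. We assume no moment or energy bound, only convergence of the product that defines the interaction.

\subsection{Previous Results}

Number rigidity was proved by Bufetov \cite{B1} for the Airy-$2$ process, in \cite{GGLL} for all scalar operators, and by Gaudreau Lamarre \cite{GL1} for the multivariate operator. Gaudreau Lamarre \cite{GL2} also showed that one sample of the spectrum determines $\be$ in the unspiked case, and the number of critical spikes in the spiked case. Our extension of rigidity to all Borel sets is a modest one, close in spirit to \cite{GL2}.

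Earlier work on the conditional positions concerns the Dirichlet case. Bufetov \cite{B2} computed conditional measures for a class of determinantal processes, which is the setting of $\be=2$. Osada and Tanemura \cite{OT} treated the logarithmic derivative and the quasi-Gibbs property for $\be=1,2,4$. The closest result is that of S.~Osada \cite{Os}, who computed the logarithmic derivative of the Airy-$\be$ process for every $\be>0$ and proved that its conditional laws in bounded intervals have densities. This is the infinitesimal form of our formula for the Dirichlet operator and bounded intervals, and we do not claim that case as new. We know of no earlier description of the conditional laws for Robin conditions at general $\be$.

In the bulk, the DLR equations for Sine$_\be$ were established in \cite{DHLM}. Their uniqueness is the subject of \cite{A}, and tail triviality of Sine$_\be$ is proved in \cite{AS}. At the edge, Bourgade and Huang \cite{BH} characterized the Airy-$\be$ process by its loop equations for rational $\be$, and conjectured the same for all $\be>0$. Corollary \ref{cor:loop} proves this. To our knowledge, Theorem \ref{thm:gibbs} is new for every choice of parameters.

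Several of our tools are borrowed. The change of variables goes back to Johansson \cite{J}, and the self-improving bound on the Stieltjes transform follows Bourgade, Mody and Pain \cite{BMP}. Contour integrals for spiked densities appear in \cite{Mo,OMH}. The entire function and the random series that we use are relatives of the stochastic Airy function of \cite{LP} and the Airy--Green function of \cite{BGS}. Monotonicity in the boundary data is central to the characterization of the Airy line ensemble in \cite{AH}. The averaging in Section \ref{sec:count} is the device of Holroyd and Soo \cite{HS}, as used in \cite{GGLL}.

\subsection{Open Problems}

We do not treat the hard edge \cite[Problem 1.2]{GGLL}, nor the bulk half of the conjecture in \cite{BH}. The restriction to classical $\be$ in higher rank comes from the definition of the operator, which suggests the following question.

\begin{problem}
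Is there an analogue of Theorems \ref{thm:main} and \ref{thm:gibbs} with two or more spikes when $\be\notin\{1,2,4\}$?
\end{problem}

\subsection{Organization}

Section \ref{sec:setup} defines the conditional weights and states the results. Section \ref{sec:outline} reduces the results to a list of lemmas and propositions, which are proved in Section \ref{sec:tech}.

\section{Setup and Main Results}\label{sec:setup}

\subsection{Stochastic Airy Operators}

Let $r\geq0$ and let $W$ be a real diagonal $r\times r$ matrix. We call $(\be,W)$ \emph{admissible} if $\be>0$ and $r\leq1$, or if $\be\in\{1,2,4\}$ and $r\geq2$. In the second case $\F$ denotes the real, complex or quaternion numbers, respectively. Let $\La=(\La_1\leq\La_2\leq\cdots)$ be the spectrum of the following operator:
\begin{itemize}
\item if $r=0$, the operator $H_\be$ with $f(0)=0$;
\item if $r=1$ and $W=w$, the operator $H_\be$ with $f'(0)=wf(0)$;
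\item if $r\geq2$, the operator $-\mathrm d^2/\mathrm dx^2+rx+\sqrt2\,\boldsymbol\xi(x)$ on $L^2([0,\infty),\F^r)$ with $f'(0)=Wf(0)$, where $\boldsymbol\xi$ is the standard matrix white noise of \cite{BV2}.
\end{itemize}
These operators are defined by quadratic forms in \cite{RRV,BV1,BV2}, and $\La_k\to\infty$ almost surely.

We use them only through their matrix approximations. For $r\leq1$, let $A_N^0$ be the symmetric tridiagonal matrix with independent entries $N(0,2/\be)$ on the diagonal and $\chi_{(N-k)\be}/\sqrt\be$, $1\leq k<N$, next to it. For $r\geq2$, let $A_N^0$ be the Hermitian matrix over $\F$ with density proportional to $e^{-\be\tr A^2/4}$. Let $\ell_1\geq\dots\geq\ell_N$ be the eigenvalues of
\[A_N=A_N^0+\sqrt N\,\big((I_r-N^{-1/3}W)\oplus0\big),\]
and put $x_k^N=N^{1/6}(2\sqrt N-\ell_k)$.

\begin{theorem}[\cite{RRV,BV1,BV2}]\label{thm:conv}
If $(\be,W)$ is admissible, then $x^N\to\La$ in the sense of finite-dimensional distributions.
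\end{theorem}

\begin{remark}
The multivariate operator may also have Dirichlet conditions in some directions. By \cite[Theorem 1.2]{BV2}, deleting those directions, or diagonalizing $W$, does not change the law of the spectrum. So our list covers every boundary condition in \cite{BV2}.
\end{remark}

\subsection{Conditional Weights}

Put $\ga_k=(3\pi k/2)^{2/3}$ and $\ka_K=\frac2\pi\ga_K^{1/2}$. Let $\X$ be the set of nondecreasing real sequences $x_k\to\infty$ for which
\[\sum_{k\leq K}\frac{x_k}{1+x_k^2}-\ka_K\]
converges as $K\to\infty$. We identify a sequence with its counting measure. The summands are eventually monotone, so the monotone density theorem gives $x_k\sim\ga_k$ for $x\in\X$. The set $\X$ contains $(\ga_k)$. It is stable under bounded perturbations that keep the order, and under adding or deleting finitely many points. For $x\in\X$, define
\begin{equation}\label{eq:zeta}
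\ze_x(z)=\lim_{K\to\infty}e^{\ka_Kz}\prod_{k\leq K}\frac{x_k-z}{|x_k-i|},
\qquad
M_x(z)=-\frac{\ze_x'(z)}{\ze_x(z)}=\lim_{K\to\infty}\Big(\sum_{k\leq K}\frac1{x_k-z}-\ka_K\Big).
\end{equation}
The function $\ze_x$ is entire and positive on $(-\infty,x_1)$, and $|\ze_x(i)|=1$.

Set $\Psi_W=1$ if $r=0$. For $r\geq1$, pick $s<x_1$ and set
\begin{equation}\label{eq:Psi}
\Psi_W(x)=\int e^{\frac\be2(s\tr W+i\tr WT)}\prod_{a=1}^r\ze_x(s+it_a)^{-\be/2}\dd T.
\end{equation}
Here $T$ ranges over the Hermitian $r\times r$ matrices over $\F$ (over $\R$ if $r=1$), and $t_1,\dots,t_r$ are its eigenvalues. We use the branch on $\{\re z<x_1\}$ that is positive on the real axis, and $\tr$ is the real part of the trace. By Lemma \ref{lem:weights} below, $\Psi_W(x)$ is a positive number that does not depend on $s$.

With $h(t)=(1+t^2)^{-r\be/4}$, the \emph{weight} of $u\in\R^n$ given $y\in\X$ is
\begin{equation}\label{eq:rho}
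\rho(u\mid y)=\prod_{j<k}|u_j-u_k|^\be\prod_{j=1}^n|\ze_y(u_j)|^\be h(u_j)\cdot\Psi_W(y\cup u).
\end{equation}
The factors $h$ cancel the normalizations $|u_j-i|$ inside $\Psi_W(y\cup u)$. For example, for the Robin condition $f'(0)=wf(0)$,
\[\rho(u\mid y)=\prod_{j<k}|u_j-u_k|^\be\prod_j|\ze_y(u_j)|^\be\cdot\frac1i\int_{s-i\infty}^{s+i\infty}e^{\be wz/2}\,\ze_y(z)^{-\be/2}\prod_j(u_j-z)^{-\be/2}\dd z,\]
where $s$ lies to the left of $y$ and $u$.

\begin{definition}
A probability measure on $\X$ satisfies the \emph{DLR equation in $B$} if, conditionally on $y=x|_{B^c}$ and $n=x(B)$, the points in $B$, taken in uniformly random order, have a density on $B^n$ proportional to $\rho(\cdot\mid y)$. It is a \emph{Gibbs measure} for $(\be,W)$ if this holds for every bounded interval $B$.
\end{definition}

\subsection{Main Results}

Throughout, $(\be,W)$ is admissible.

\begin{theorem}\label{thm:main}
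Almost surely $\La\in\X$. Moreover:
\begin{enumerate}
\item There is a measurable function $F$ of point configurations such that, almost surely, $\La(B)=F(\La|_{B^c})$ for all Borel sets $B\subset\R$ simultaneously. The value $\infty$ is allowed.
\item Fix a Borel set $B$ and condition on $\La|_{B^c}=y$. For almost every $y$ with $n=F(y)<\infty$, the eigenvalues in $B$, taken in uniformly random order, have the density
\[\frac{\rho(u\mid y)}{\int_{B^n}\rho(u'\mid y)\dd u'},\qquad u\in B^n.\]
In particular, their law and Lebesgue measure on $B^n$ are mutually absolutely continuous.
\end{enumerate}
\end{theorem}

If $B$ is bounded above, then $n$ is always finite. So part (1) contains the main theorem of \cite{GGLL}, and part (2) solves \cite[Problem 1.3]{GGLL}. The converse is as follows.

\begin{theorem}\label{thm:gibbs}
A probability measure on $\X$ is a Gibbs measure for $(\be,W)$ if and only if it is the law of $(\La_k+c)_{k\geq1}$ for some real random variable $c$ independent of $\La$. The shift is recovered from the configuration as $c=\lim_k(x_k-\ga_k)$.
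\end{theorem}

\begin{corollary}\label{cor:tail}
The tail $\sigma$-field $\bigcap_n\sigma(\La_k:k>n)$ is trivial. If $W'$ has the same size as $W$, then the laws of the spectra for $(\be,W')$ and $(\be,W)$ are equivalent, with density a constant multiple of $\Psi_{W'}/\Psi_W$.
\end{corollary}

Thus one sample reveals the number of critical spikes \cite{GL2}, but not their values.

For the last result, we call
\begin{equation}\label{eq:particle}
M(z)=a+bz+\sum_k\Big(\frac1{x_k-z}-\frac{x_k}{1+x_k^2}\Big)
\end{equation}
a \emph{particle function} if $a\in\R$, $b\geq0$, and $(x_k)$ is a finite or countable family of reals with $\sum_k(1+x_k^2)^{-1}<\infty$. We write $f[s,t]=(f(s)-f(t))/(s-t)$ and $f[t,t]=f'(t)$.

\begin{corollary}\label{cor:loop}
Let $\be>0$, and let $M$ be a random particle function such that $M(z)$ has all moments for $z\notin\R$. Suppose that for all $p\geq0$ and all nonreal $z,z_1,\dots,z_p$,
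\begin{multline}\label{eq:loop}
\E\Big[\Big(M(z)^2+\frac{2-\be}\be M'(z)+z\Big)\prod_{j=1}^pM(z_j)\Big]\\
+\frac2\be\sum_{j=1}^p\E\Big[\partial_{z_j}M[z,z_j]\prod_{l\neq j}M(z_l)\Big]=0.
\end{multline}
Then $(x_k)$ has the law of the spectrum of $H_\be$ with the Dirichlet condition.
\end{corollary}

After the reflection $s(w)=-M(-w)$, the hypothesis is \cite[Assumption 1.10]{BH}.

\section{Proof Outline}\label{sec:outline}

The proof rests on two facts. First, the DLR equations force $x_k-\ga_k$ to converge. Second, once $\Psi_W$ is divided out, the conditional laws are monotone in the outside configuration. A Gibbs measure with limit $0$ can therefore be squeezed between two small translates of the spectrum.

\begin{notation}
We write $\eta=\im z$, $v_z(t)=1/(t-z)$ and $\langle f\rangle=\sum_kf(x_k)$. The constant $C$ changes from line to line. In almost sure statements it may depend on the configuration.
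\end{notation}

\subsection{Step 1 - Properties of the Weights}

A finite configuration $x$ together with a number $\ka$ has its own function $\ze(z)=e^{\ka z}\prod_k(x_k-z)/|x_k-i|$. We write $\Psi_W(x;\ka)$ for \eqref{eq:Psi} formed with this function. For $x\in\X$ and $A>0$, let $\K_A(x)\subset\X$ be the set of nondecreasing sequences $x'$ with $\sup_k|x_k'-x_k|\leq A$. It is compact in the product topology.

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item For $x\in\X$, the integral $\Psi_W(x)$ converges absolutely, is positive, and does not depend on $s$.
\item Take a sequence of configurations that either lie in $\X$ or are finite with sizes tending to infinity. If they converge coordinatewise to $x\in\X$, and their $\ze$-functions converge locally uniformly to $\ze_x$, then their values of $\Psi_W$ converge to $\Psi_W(x)$. In particular, $\Psi_W$ is continuous on each $\K_A(x)$.
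\item For large $N$, the density of $x^N$ is proportional to
\[\prod_{j<k}|x_j-x_k|^\be\prod_ke^{\be N^{1/3}x_k-\frac\be4N^{-1/3}x_k^2}\,h(x_k)\cdot\Psi_W(x;N^{1/3}).\]
\item As functions of $u$, the weight $\rho(u+c\mid y+c)$ is proportional to $\rho(u\mid y)$, and $\rho(u,u'\mid y)$ is proportional to $\rho(u\mid y\cup u')$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:equiv}
For a probability measure on $\X$, the following are equivalent, and they characterize Gibbs measures.
\begin{enumerate}
\item[(a)] The DLR equation holds in $[-L,L]$ for an unbounded set of $L>0$.
\item[(b)] For each $n$, conditionally on $y=(x_k)_{k>n}$, the vector $(x_1,\dots,x_n)$ has a density proportional to
$\bar\rho(u\mid y)=\rho(u\mid y)\mathbf 1_{\{u_1<\dots<u_n<y_1\}}$.
\item[(c)] For every Borel set $B$, the DLR equation in $B$ holds on the event $x(B)<\infty$.
\end{enumerate}
\end{lemma}

\subsection{Step 2 - Locating the Points}

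Let $\mathcal D=\{z:|z|\geq10,\ \eta\geq|z|^{-1/10}\}$. Fix a set $\Z\subset\mathcal D$ with polynomially many points in large discs, such that every $z\in\mathcal D$ is within $|z|^{-6}$ of $\Z$. For $z\in\mathcal D$, put
\[\eps_z=\eta|z|^{-3/4},\qquad\tau_z=|z|^{1/20}.\]
Then $\eps_z\leq\eta^2/4$ and $\sum_{z\in\Z}e^{-\tau_z}<\infty$. The following lemma is deterministic.

\begin{lemma}\label{lem:det}
Let $M$ be a particle function whose poles $x_1\leq x_2\leq\cdots$ are bounded below. Suppose that for some $c\in\R$ and $C<\infty$,
\begin{equation}\label{eq:quad}
|M(z)^2+z-c|\leq C\Big(\frac{\tau_z}{\eps_z}+\frac{\eps_z|M(z)|^2}{\eta^2}\Big),\qquad z\in\Z.
\end{equation}
Then there are infinitely many poles, $x_k-\ga_k\to c$, and $M=M_x$.
\end{lemma}

For the matrix model, set
\[M_N(z)=\sum_{k=1}^N\frac1{x_k^N-z}-N^{1/3}+\tfrac12N^{-1/3}z.\]

\begin{lemma}\label{lem:finite}
There is $C=C(\be,r)$ such that for $\eta>0$, $0<\eps\leq\eta^2/2$, $\tau\geq1$ and $N\geq\max(\eps^3,r)$,
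\[\PP\Big[\big|M_N(z)^2+z-\tfrac14N^{-2/3}z^2\big|>C\Big(\frac\tau\eps+\frac{\eps|M_N(z)|^2}{\eta^2}\Big)\Big]\leq4e^{-\tau}.\]
\end{lemma}

These two lemmas allow us to pass to the limit in the finite conditional laws.

\begin{proposition}\label{prop:exist}
Almost surely $\La_k-\ga_k\to0$, and the law of $\La$ is a Gibbs measure. For $\eta>0$, $0<\eps\leq\eta^2/2$ and $\tau\geq1$,
\begin{equation}\label{eq:limitbound}
\PP\Big[|M_\La(z)^2+z|>C\Big(\frac\tau\eps+\frac{\eps|M_\La(z)|^2}{\eta^2}\Big)\Big]\leq4e^{-\tau}.
\end{equation}
\end{proposition}

The argument behind Lemma \ref{lem:finite} uses only that a likelihood ratio has mean one. It therefore extends to Gibbs measures, for which no moments are available.

\begin{proposition}\label{prop:shift}
Under any Gibbs measure, $c(x)=\lim_k(x_k-\ga_k)$ exists and is finite almost surely.
\end{proposition}

\subsection{Step 3 - Monotonicity and Uniqueness}

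\begin{proposition}\label{prop:unique}
Let $W$ and $W'$ have the same size. Let $P$ and $P'$ be Gibbs measures for $(\be,W)$ and $(\be,W')$, with $c(x)=0$ almost surely under both. Then $\Psi_W^{-1}P$ and $\Psi_{W'}^{-1}P'$ are proportional. In particular, $P=P'$ if $W=W'$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:gibbs} and Corollary \ref{cor:tail}]
We use condition (b) of Lemma \ref{lem:equiv}. It is preserved by mixtures, by conditioning on tail events, and, by Lemma \ref{lem:weights}(4), by translations. With Proposition \ref{prop:exist}, this shows that the law of $\La+c$ is Gibbs and that $c$ is the stated limit.

Conversely, let $P$ be Gibbs. The limit $c(x)$ of Proposition \ref{prop:shift} is a function of $(x_k)_{k>n}$ for every $n$. Condition $P$ on an event $\{c(x)\in I\}$ of positive probability. The result satisfies (b), and by Lemma \ref{lem:weights}(4) so does its image under $x\mapsto x-c(x)$. By Proposition \ref{prop:unique}, this image is the law of $\La$, whatever the Borel set $I$. Hence $x-c(x)$ has the law of $\La$ and is independent of $c(x)$.

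Similarly, conditioning $\La$ on a tail event of positive probability does not change its law, so the event has probability one. The second claim of the corollary follows from Propositions \ref{prop:exist} and \ref{prop:unique}.
\end{proof}

Corollary \ref{cor:loop} follows from Theorem \ref{thm:gibbs} and the next lemma.

\begin{lemma}\label{lem:loop}
Under the hypotheses of Corollary \ref{cor:loop}, the poles are almost surely bounded below and satisfy $x_k-\ga_k\to0$. Their law is a Gibbs measure for $r=0$.
\end{lemma}

\subsection{Step 4 - Counting and Conclusion}\label{sec:count}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $R>0$, let
\[X_R=\sum_k\frac{R^2}{\La_k^2+R^2}-\frac{R^{3/2}}{\sqrt2}=R\,\im\big(M_\La(iR)+\sqrt{-iR}\big).\]
Apply \eqref{eq:limitbound} with $z=iR$ and $\eps=\sqrt R$, and use $|M_\La|^2\leq|M_\La^2+z|+R$. For large $R$, this gives $|M_\La^2+z|\leq C\tau R^{-1/2}$ outside an event of probability $4e^{-\tau}$. Since $\im(M_\La-\sqrt{-z})\geq\sqrt{R/2}$, we get $\PP[|X_R|>C\tau]\leq4e^{-\tau}$. So $X_R$ is bounded in $L^2$ as $R\to\infty$.

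By the Banach--Saks theorem, there are $R_l\to\infty$ such that the Ces\`aro means of $X_{R_l}$ converge in $L^2$. A subsequence of them converges almost surely. We thus have deterministic numbers $d_j$, and functions $0\leq\phi_j\leq1$ tending pointwise to $1$, such that
\[\sum_k\phi_j(\La_k)-d_j\longrightarrow X\qquad\text{almost surely.}\]
The limit is unchanged if each of the first $n$ terms of the sum is replaced by $1$. Hence $X$ is tail measurable, and by Corollary \ref{cor:tail} it is almost surely a constant $d$. Define
\[F(\mu)=\liminf_{j\to\infty}\Big(d+d_j-\int\phi_j\dd\mu\Big).\]
On the event of convergence to $d$, every Borel set $B$ satisfies
\[F(\La|_{B^c})=\liminf_j\sum_{\La_k\in B}\phi_j(\La_k)=\La(B),\]
by Fatou's lemma and $\phi_j\leq1$. This proves (1). Part (2) follows from (1), Proposition \ref{prop:exist} and Lemma \ref{lem:equiv}(c). The density is positive almost everywhere because $\Psi_W>0$ and $\ze_y$ has countably many zeros.
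\end{proof}

\section{Technical Results}\label{sec:tech}

\subsection{Proof of Lemma \ref{lem:weights}}

Recall from \cite{DE} that the eigenvalues of $A_N^0$ have density proportional to $\prod_{j<k}|\ell_j-\ell_k|^\be e^{-\be\sum\ell_k^2/4}$. They are independent of the vectors $q_1,\dots,q_N$ formed by the first $r$ coordinates of the normalized eigenvectors. For $r=1$, the vector $(|q_k|^2)$ is Dirichlet with all parameters $\be/2$. For $r\geq2$, we may take $(q_1,\dots,q_N)$ to be the first $r$ rows of a Haar unitary matrix over $\F$. For $r=0$, this gives (3), and (1) and (2) are trivial. So let $r\geq1$ until the proof of (4).

For a configuration with at least $m$ points and $s<x_1$,
\[|\ze(s+it)|\geq\ze(s)\prod_{k\leq m}\Big(1+\frac{t^2}{(x_k-s)^2}\Big)^{1/2}.\]
The integrand in \eqref{eq:Psi} is therefore $O((1+\|T\|^2)^{-m\be/4})$, which is integrable for large $m$. Dominated convergence gives the first assertion of (2), for each fixed $s$. The map $x'\mapsto\ze_{x'}$ is continuous on $\K_A(x)$, because $\partial_t\log\big((t-z)/|t-i|\big)=O(t^{-2})$ locally uniformly in $z$, and $\sum\ga_k^{-2}<\infty$. This gives the second assertion.

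Next we express $\Psi_W$ as a probability density. Let $G_1,G_2,\dots$ be independent. For $r=1$ they are Gamma variables with shape and rate $\be/2$. For $r\geq2$, $G_k=g_kg_k^*$, where $g_k\in\F^r$ has density proportional to $e^{-\be|g|^2/2}$. In both cases $\E G_k=I$. For a finite or infinite configuration, set
\[Y=-\frac{\ze'(s)}{\ze(s)}I+\sum_k\frac{G_k-I}{x_k-s},\]
where the series converges in $L^2$. Diagonalizing $T$ gives
\[\E e^{\frac{i\be}2\tr TY}=\prod_a\big(\ze(s+it_a)/\ze(s)\big)^{-\be/2}.\]
By Fourier inversion, $Y$ has a bounded continuous density $p$, and for a constant $C>0$,
\begin{equation}\label{eq:density}
\Psi_W=Ce^{\frac\be2s\tr W}\ze(s)^{-r\be/2}p(-W).
\end{equation}

Suppose the configuration has $m$ points, with $m$ large. Write the $r\times m$ matrix with columns $g_k/\sqrt{x_k-s}$ in polar form $S^{1/2}(q_1,\dots,q_m)$. For $r=1$, use the Gamma--Dirichlet factorization instead. Wishart's formula for the Jacobian shows that the density of $\sum_{k\leq m}G_k/(x_k-s)$ at a positive definite $S$ is
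\begin{equation}\label{eq:wishart}
C_m(\det S)^{\frac\be2(m-r+1)-1}e^{\frac\be2s\tr S}\prod_k(x_k-s)^{r\be/2}\;\E e^{-\frac\be2\sum_kx_kq_k^*Sq_k}.
\end{equation}
If $S=\ka I-W$ is positive definite, then \eqref{eq:density} and \eqref{eq:wishart} give
\begin{equation}\label{eq:spherical}
\prod_kh(x_k)\cdot\Psi_W(x;\ka)=C(m,\ka,W)\,\E e^{-\frac\be2\sum_kx_kq_k^*Sq_k}.
\end{equation}
This does not depend on $s$. Applying (2) to the truncations $(x_1,\dots,x_K;\ka_K)$, we see that $\Psi_W(x)$ does not depend on $s$ for $x\in\X$.

Let $\Theta=I_r-N^{-1/3}W$. The density of $A_N$ with respect to $A_N^0$ is proportional to $\exp(\frac\be2\sqrt N\sum_k\ell_kq_k^*\Theta q_k)$. Substitute $\ell_k=2\sqrt N-N^{-1/6}x_k$, use $\sum_kq_kq_k^*=I$, and average over the $q_k$. Then \eqref{eq:spherical} with $\ka=N^{1/3}$ gives (3).

To prove positivity for $x\in\X$, write $Y=Y_1+Y_2$ with $Y_1=\sum_{k\leq m}G_k/(x_k-s)$. By \eqref{eq:wishart}, the continuous density $p_1$ of $Y_1$ is positive on the positive definite cone. As $p(-W)=\E p_1(-W-Y_2)$, it suffices to show that $Y_2<-W$ with positive probability. For $K>m$,
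\[Y_2=\sum_{m<k\leq K}\frac{G_k}{x_k-s}+\sum_{k>K}\frac{G_k-I}{x_k-s}+\Big(M_x(s)-\sum_{k\leq K}\frac1{x_k-s}\Big)I.\]
The last coefficient tends to $-\infty$ with $K$. For large $K$, the two sums are independent and each has norm at most $1$ with positive probability. This proves (1).

Finally, \eqref{eq:zeta} gives
\[\ze_{y\cup u}(z)=\ze_y(z)\prod_j\frac{u_j-z}{|u_j-i|},\qquad\ze_{y+c}(z+c)=C(y,c)\ze_y(z),\]
with $C(y,c)>0$. Inserting these in \eqref{eq:rho}, and replacing $s$ by $s+c$ for the translation, proves (4).\qed

\subsection{Proof of Lemma \ref{lem:equiv}}

We use two observations. First, by Lemma \ref{lem:weights}(4), if finitely many points have the conditional density $\rho$, then conditioning on some of them leaves the others with density $\rho$. Second, if a measure is a multiple of $\rho\dd u$ on each set of an increasing sequence, then it is a multiple of $\rho\dd u$ on their union.

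Assume (a), and work on the event $\{-L\leq x_1,\ x_{n+1}\leq L\}$. Apply the DLR equation in $[-L,L]$, and condition further on the points of this interval with index above $n$. This shows that, given $y=(x_k)_{k>n}$ with $y_1\leq L$, the law of $(x_1,\dots,x_n)$ restricted to $\{u_1\geq-L\}$ is a multiple of $\bar\rho\dd u$. Letting $L\to\infty$ gives (b).

Assume (b). For $m\geq n$, let $\Omega_m$ be the event that $x(B)=n$ and that all points in $B$ have index at most $m$. Apply (b) to the first $m$ points, and condition further on those of them that lie outside $B$. Given $\Omega_m$ and $y=x|_{B^c}$, the points in $B$ then have a density proportional to $\rho(\cdot\mid y)$ on $(B\cap(-\infty,y_{m-n+1}))^n$. Given $y$ and $x(B)=n$, the event $\Omega_m$ says exactly that they lie in this set. Letting $m\to\infty$ gives (c).

Clearly (c) implies the Gibbs property, which implies (a).\qed

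\subsection{Proof of Lemma \ref{lem:det}}

The right side of \eqref{eq:quad} is $C(|z|^{4/5}+|z|^{-3/4}|M|^2)/\eta$, and $1/\eta\leq|z|^{1/10}$. For large $z\in\Z$ we deduce first $|M|^2\leq C|z|$, and then
\begin{equation}\label{eq:quad2}
|M(z)^2+z-c|\leq C|z|^{4/5}/\eta.
\end{equation}
By \eqref{eq:particle}, $|M|\leq C|z|^2/\eta$ and $|M'|\leq|M|/\eta$. Thus $|(M^2)'|\leq C|z|^5$ near $\mathcal D$, and \eqref{eq:quad2} extends to all large $z\in\mathcal D$.

Let $m(z)=-\sqrt{c-z}$. Then $(M/m)^2=1+O(|z|^{-1/10})$ on the connected set $\mathcal D\cap\{|z|\geq R\}$, for large $R$. On the imaginary axis $\im M\geq0$ and $\arg m\to3\pi/4$. So $M/m$ is close to $+1$ on the whole set, and there
\begin{equation}\label{eq:local}
|M(z)-m(z)|\leq C|z|^{3/10}/\eta.
\end{equation}

We now count poles by Pleijel's method. Let $E$ be large and not a pole, and let $\Gamma$ be the polygonal path through $-E$, $-E+iE$, $E+iE$, $E$. Then
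\[\frac1\pi\im\int_\Gamma M\dd z=\#\{k:x_k\leq E\},\qquad\frac1\pi\im\int_\Gamma m\dd z=\frac2{3\pi}(E-c)^{3/2}.\]
Put $\eta_0=E^{-1/10}$. By \eqref{eq:local}, the part of $\Gamma$ above height $\eta_0$ contributes $O(E^{3/10}\log E)$ to the difference. For the remaining segment at $E$, write $d_k=x_k-E$. Then
\begin{align*}
\int_0^{\eta_0}\big|\re M(E+it)-\re M(E+i\eta_0)\big|\dd t
&\leq\sum_k\frac{\eta_0^2}{d_k^2+\eta_0^2}\int_0^{\eta_0}\frac{|d_k|\dd t}{d_k^2+t^2}\\
&\leq\frac\pi2\,\eta_0\im M(E+i\eta_0).
\end{align*}
So this segment contributes $O(\eta_0\sqrt E)$, both for $M$ and for $m$. The segment at $-E$ is treated in the same way. Therefore
\[\#\{k:x_k\leq E\}=\frac2{3\pi}(E-c)^{3/2}+O(E^{2/5}),\]
which gives $x_k=\ga_k+c+O(\ga_k^{-1/10})$. In particular $x\in\X$.

The difference $M-M_x$ is affine. By \eqref{eq:local}, $M(z)+\sqrt{-z}\to0$ as $z\to i\infty$. The same is true of
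\[M_x(z)+\sqrt{-z}=\int_0^\infty\Big(\frac1{x_{\lceil t\rceil}-z}-\frac1{\ga_t-z}\Big)\dd t,\]
by dominated convergence, since $x_{\lceil t\rceil}-\ga_t$ is bounded. Hence $M=M_x$.\qed

\subsection{Proof of Lemma \ref{lem:finite}}

We begin with the unperturbed matrix $A_N^0$. Put
\[Q(f)=\sum_{j,k}|f[x_j,x_k]|^2,\qquad\sigma=\sum_k|x_k-z|^{-2}\leq|M_N(z)|/\eta.\]
Since $v_z[s,t]=-v_z(s)v_z(t)$, we have $Q(v_z)=\sigma^2$.

Let $f$ be real and smooth with $|f'|\leq1/2$. Let $D_f$ be the Jacobian of the map $(x_k)\mapsto(x_k+f(x_k))$, multiplied by the ratio of the densities at the image and at $x$. Then $\E D_f=1$. The inequality $\log(1+a)\geq a-a^2$ for $|a|\leq1/2$ gives
\[\log D_f\geq\cL_N(f)-(1+\be)Q(f)-\tfrac\be4N^{-1/3}\langle f^2\rangle,\]
where
\[\cL_N(f)=\langle f'\rangle-\be\sum_kf(x_k)M_N^{(k)}(x_k)\]
and $M_N^{(k)}$ is $M_N$ with its $k$-th pole removed.

Take $f=\eps\re(\omega v_z)$ with $\omega\in\{\pm1,\pm i\}$. By Markov's inequality, all four ratios satisfy $\log D_f\leq\tau$ outside an event of probability $4e^{-\tau}$. Off that event, since $\eps N^{-1/3}\leq1$,
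\[\eps|\cL_N(v_z)|\leq C(\tau+\eps^2\sigma^2+\eps\sigma).\]
Comparing poles and polynomial parts in $z$ gives the identity
\[M_N(z)^2=\langle v_z^2\rangle+2\sum_kv_z(x_k)M_N^{(k)}(x_k)-z+\tfrac14N^{-2/3}z^2.\]
So $\cL_N(v_z)=-\frac\be2\big(M_N^2+z-\frac14N^{-2/3}z^2\big)+O(\sigma)$. As $\sigma\leq1/\eps+\eps\sigma^2$, the lemma follows for $A_N^0$.

The difference $A_N-A_N^0$ has rank at most $r$, so the eigenvalue counting functions differ by at most $r$. Hence the two versions of $M_N(z)$ differ by at most $\pi r/\eta$. This changes the two sides of the inequality by at most
\[C\Big(\frac{|M_N|}\eta+\frac1{\eta^2}+\frac\eps{\eta^4}\Big)\leq C\Big(\frac1\eps+\frac{\eps|M_N|^2}{\eta^2}\Big),\]
which is absorbed in the constant.\qed

\subsection{Proof of Proposition \ref{prop:exist}}

\subsubsection{Convergence of the $\ze$-functions}

Lemma \ref{lem:finite}, with $z=i$ and a small fixed $\eps$, shows that $M_N(i)$ is tight. Particle functions that are bounded at $i$ form a normal family on the upper half plane. By Theorem \ref{thm:conv} and Skorokhod's theorem, we may pass to a subsequence and assume that, almost surely, $x^N\to\La$ coordinatewise and $M_N\to M$ locally uniformly on that half plane.

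Let $M_N^{>m}$ be $M_N$ with its first $m$ poles removed. On compact subsets of $\{\re z<\La_{m+1}\}$, for large $N$,
\[|M_N^{>m}(z)-M_N^{>m}(i)|\leq C\im M_N(i).\]
By Vitali's theorem, $M_N^{>m}$ converges locally uniformly on this half plane. Since $m$ is arbitrary, $M$ is meromorphic and real on the real axis, and the Nevanlinna representation shows that it is a particle function with poles $\La$.

By Lemma \ref{lem:finite} and the portmanteau theorem, $M$ satisfies \eqref{eq:limitbound}. The Borel--Cantelli lemma then gives \eqref{eq:quad} with $c=0$ and a random $C$. By Lemma \ref{lem:det}, $\La_k-\ga_k\to0$ and $M=M_\La$.

Fix $n$. Split $x^N=(a^N,y^N)$ and $\La=(a,y)$ after the $n$-th point, and form $\ze_{y^N}$ with $\ka=N^{1/3}$. For $s<y_1$, integrating the convergent logarithmic derivatives shows that $\ze_{y^N}/\ze_{y^N}(s)\to\ze_y/\ze_y(s)$ locally uniformly on $\C$. Since $|\ze_{y^N}(i)|=|\ze_y(i)|=1$, in fact $\ze_{y^N}\to\ze_y$.

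By Lemma \ref{lem:weights}(3), the conditional density of $a^N$ given $y^N$ is proportional to a function $\bar\rho_N$. It is given by the formula for $\bar\rho(\cdot\mid y^N)$ with $\ka=N^{1/3}$, times $\prod_je^{-\be N^{-1/3}u_j^2/4}$. By Lemma \ref{lem:weights}(2), $\bar\rho_N$ converges locally uniformly to the continuous function $\bar\rho=\bar\rho(\cdot\mid y)$.

\subsubsection{The DLR equations}

To avoid normalizing constants, set
\[\alpha(a,u)=\frac{\bar\rho(u)}{\bar\rho(a)+\bar\rho(u)}\in[0,1],\]
with $\alpha=0$ when $\bar\rho(u)=0$. Define $\alpha_N$ from $\bar\rho_N$ in the same way. Then $\alpha_N(a^N,u)\to\alpha(a,u)$ for every $u$ off the boundary of the chamber $\{u_1<\dots<u_n<y_1\}$.

Let $\phi(a,u,y)$ be bounded and continuous, compactly supported in $(a,u)$, and dependent on finitely many coordinates of $y$. Since $\bar\rho_N(a)\alpha_N(a,u)$ is symmetric in $a$ and $u$,
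\[\E\int\big(\phi(a^N,u,y^N)-\phi(u,a^N,y^N)\big)\alpha_N(a^N,u)\dd u=0.\]
This identity passes to the limit by dominated convergence. Let $\mu_y$ be the conditional law of $a$ given $y$. It follows that, for almost every $y$, the measure $\mu_y(\mathrm da)\alpha(a,u)\dd u$ is symmetric in $a$ and $u$. Multiplying by $\bar\rho(a)+\bar\rho(u)$ gives
\[\mu_y(\mathrm da)\,\bar\rho(u)\dd u=\bar\rho(a)\dd a\;\mu_y(\mathrm du).\]
Integrate $u$ over a compact set on which $\bar\rho$ has positive integral. We find that $\mu_y$ is a multiple of $\bar\rho(a)\dd a$, which is condition (b) of Lemma \ref{lem:equiv}.\qed

\subsection{Proof of Proposition \ref{prop:shift}}

Under a Gibbs measure the points are almost surely distinct. Write $M=M_x$, and define $M^{(k)}$, $Q$ and $\sigma$ as in the proof of Lemma \ref{lem:finite}. For compactly supported smooth $f$, set
\begin{equation}\label{eq:L}
\cL(f)=\langle f'\rangle+\be\lim_{K\to\infty}\Big(\sum_{j<k\leq K}f[x_j,x_k]+\ka_K\langle f\rangle\Big).
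\end{equation}
For distinct points this equals $\langle f'\rangle-\be\sum_kf(x_k)M^{(k)}(x_k)$.

Fix a smooth even function $\chi$ that equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and satisfies $0\leq\chi\leq1$ and $|\chi'|\leq2$. Put $\chi_L=\chi(\cdot/L)$.

\subsubsection{Change of variables}

Let $f$ be real, smooth and compactly supported, with $|f'|\leq1/2$. Put $x^f=(x_k+f(x_k))_k$. Take an interval $B$ containing the support of $f$, let $u$ be the points in $B$, and let $y$ be the others. By the DLR equation, the variable
\[D_f=\frac{\rho(u^f\mid y)}{\rho(u\mid y)}\prod_j(1+f'(u_j))\]
has mean one. As before,
\[\log D_f\geq\cL(f)-(1+\be)Q(f)+R(f),\qquad R(f)=\sum_k\log\frac{h(x_k^f)}{h(x_k)}+\log\frac{\Psi_W(x^f)}{\Psi_W(x)}.\]

We use $f=f_{z,\omega,L}=\eps_z\re(\omega\chi_Lv_z)$, where $L$ is an integer, $z\in\Z$, $|z|\leq L/2$ and $\omega\in\{\pm1,\pm i\}$. These functions satisfy $|f'|\leq2\eps_z/\eta^2\leq1/2$ and $|f|\leq1$.

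We claim that $|R(f)|\leq C$, uniformly in $z,\omega,L$. Since $x^f\in\K_1(x)$, the term with $\Psi_W$ is bounded by compactness and Lemma \ref{lem:weights}. By Cauchy--Schwarz, the sum is at most $C\sum_k|f(x_k)|/|x_k-i|\leq C(\eps_z^2\sigma)^{1/2}$. Finally, $x_k\sim\ga_k$ gives
\[\eps_z^2\sigma\leq|z|^{-3/2}\Big(\#\{k:|x_k|\leq2|z|\}+4|z|^2\sum_{|x_k|>2|z|}x_k^{-2}\Big)\leq C.\]

The sums $\sum_{|z|\leq L/2}\sum_\omega e^{-\tau_z}D_{f_{z,\omega,L}}$ have expectations bounded in $L$. By Fatou's lemma, they are almost surely bounded along some random sequence $L\to\infty$. Along that sequence, for all $z\in\Z$ with $|z|\leq L/2$,
\begin{equation}\label{eq:cutbound}
|\cL(\chi_Lv_z)|\leq C\big(\tau_z/\eps_z+\eps_zQ(\chi_Lv_z)\big),
\end{equation}
where $C$ depends on neither $z$ nor $L$.

\subsubsection{Removing the cutoff}

Fix $z$ and let $g=(1-\chi_L)v_z$. For large $L$, all points lie in $[-L,\infty)$, and there $|g'(t)|\leq C(t+2L)^{-2}$. Integrating gives $|g[s,t]|\leq C(s+2L)^{-1}(t+2L)^{-1}$. Since $\sum_k(x_k+2L)^{-2}\to0$, we obtain
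\begin{equation}\label{eq:Qlimit}
Q(\chi_Lv_z)\to\sigma^2,\qquad\langle(\chi_Lv_z)'\rangle\to-M'(z).
\end{equation}

For the remaining term of $\cL$, we use the extension
\begin{equation}\label{eq:ext}
\tilde f(a+ib)=\big(f(a)+ibf'(a)-\tfrac12b^2f''(a)\big)\chi(b)
\end{equation}
of a function $f\in C_c^\infty(\R)$. It satisfies $|\bar\partial\tilde f|\leq Cb^2$. The function $J=M^2-M'$ has simple poles at the $x_k$, with residues $-2M^{(k)}(x_k)$. For $|z|\leq L/2$, the Cauchy--Pompeiu formula gives
\begin{equation}\label{eq:CP}
J(z)-2\sum_k\chi_L(x_k)v_z(x_k)M^{(k)}(x_k)=I_L(z):=-\frac1\pi\int_\C\bar\partial\tilde\chi(u)\frac{J(Lu)}{u-z/L}\dd A(u),
\end{equation}
where $\mathrm dA$ is area measure. The number $c_L=I_L(0)$ is real, by symmetry under complex conjugation.

With $\theta_L(t)=x_{\lceil L^{3/2}t\rceil}/L$, which converges to $\ga_t$, we have
\[\frac{M(Lu)-M(i)}{\sqrt L}=\int_0^\infty\frac{(u-i/L)\dd t}{(\theta_L(t)-u)(\theta_L(t)-i/L)}.\]
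For $|u|\leq3$ the integrand is at most $C/\big(|\im u|\,\ga_t(1+\ga_t)\big)$, which is integrable in $t$. So $M(Lu)/\sqrt L\to-\sqrt{-u}$ for nonreal $u$, and $|M(Lu)|\leq C\sqrt L/|\im u|$. Consequently $J(Lu)/L\to-u$ and $|J(Lu)|\leq CL/|\im u|^2$. Since $\bar\partial\tilde\chi$ vanishes on $[-1,1]^2$, dominated convergence gives
\[I_L(z)-c_L=-\frac z\pi\int\bar\partial\tilde\chi(u)\frac{J(Lu)/L}{u(u-z/L)}\dd A(u)\longrightarrow\frac z\pi\int\frac{\bar\partial\tilde\chi(u)}u\dd A(u)=-z.\]
Combining this with \eqref{eq:Qlimit} and \eqref{eq:CP}, we get, for each fixed $z$,
\[\cL(\chi_Lv_z)=-M'(z)-\tfrac\be2\big(M(z)^2-M'(z)+z-c_L\big)+o(1).\]

Now \eqref{eq:cutbound} at a single point of $\Z$ shows that $c_L$ is bounded along our sequence. Let $c$ be a limit point. Pass to the limit in \eqref{eq:cutbound} for each $z\in\Z$, and use $|M'|\leq\sigma\leq1/\eps_z+\eps_z\sigma^2$ and $\sigma\leq|M|/\eta$. This gives \eqref{eq:quad}, and Lemma \ref{lem:det} completes the proof.\qed

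\subsection{Proof of Proposition \ref{prop:unique}}

We use the Holley--Preston inequality \cite{P}. It states that if two probability densities on $\R^n$ satisfy
\begin{equation}\label{eq:holley}
p(u\wedge u')\,p'(u\vee u')\geq p(u)\,p'(u')\qquad\text{for all }u,u',
\end{equation}
then $\int\phi\,p\leq\int\phi\,p'$ for every bounded increasing measurable $\phi$.

Let $\K=\K_A(\ga)$, where $A$ is large and is not an atom of $\sup_k|x_k-\ga_k|$ under $P$ or $P'$. Let $\hat P$ and $\hat P'$ be the normalizations of $\mathbf 1_\K\Psi_W^{-1}P$ and $\mathbf 1_\K\Psi_{W'}^{-1}P'$. They are well defined because $\Psi_W$ and $\Psi_{W'}$ are continuous and positive on the compact set $\K$. For small $\delta>0$, let $\hat P'_\delta$ be defined like $\hat P'$, with the same $\K$, but starting from the translate of $P'$ by $\delta$. That translate is also Gibbs.

By Lemma \ref{lem:equiv}(b), under each of these three measures the conditional density of $(x_1,\dots,x_n)$ given $y=(x_k)_{k>n}$ is
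\[p_y(u)\propto\mathbf 1_{\{u_1<\dots<u_n<y_1\}}\prod_{j<k}(u_k-u_j)^\be\prod_j\ze_y(u_j)^\be h(u_j)\mathbf 1_{\{|u_j-\ga_j|\leq A\}}.\]

We check that $p_y$ and $p_{y'}$ satisfy \eqref{eq:holley} when $y\leq y'$ coordinatewise. If $p_y(u)p_{y'}(u')>0$, then $u\wedge u'$ and $u\vee u'$ satisfy the constraints for $y$ and $y'$, respectively. The factors $h$ are the same on both sides. For the pair factors, the difference
\[(u_k\wedge u_k'-u_j\wedge u_j')(u_k\vee u_k'-u_j\vee u_j')-(u_k-u_j)(u_k'-u_j')\]
equals either $0$ or $|u_j-u_j'||u_k-u_k'|$. For the remaining factors, it is enough that $\ze_{y'}/\ze_y$ is nondecreasing on $(-\infty,y_1)$. This holds because its logarithmic derivative is
\[\sum_k\Big(\frac1{y_k-t}-\frac1{y_k'-t}\Big)\geq0.\]

Let $\phi$ be a bounded, continuous, increasing function of finitely many coordinates. Sample $x$ from $\hat P$ and $x'$ from $\hat P'_\delta$, independently. Then $x_k'-x_k\to\delta$ almost surely. Conditioning on the points of index above $n$, for large $n$, gives
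\[\int\phi\dd\hat P-\int\phi\dd\hat P'_\delta\leq2\|\phi\|_\infty\,\PP[x_k>x_k'\text{ for some }k>n].\]
The right side tends to $0$ as $n\to\infty$.

As $\delta\to0$, we have $\int\phi\dd\hat P'_\delta\to\int\phi\dd\hat P'$. This follows by dominated convergence from the choice of $A$ and the continuity of $\Psi_{W'}^{-1}$ on $\K$. Thus $\int\phi\dd\hat P\leq\int\phi\dd\hat P'$, and by symmetry equality holds. Such functions $\phi$ determine the law, so $\hat P=\hat P'$. The sets $\K_A(\ga)$ increase to a set of full measure under $P$ and $P'$, and the proposition follows.\qed

\subsection{Proof of Lemma \ref{lem:loop}}

\subsubsection{Location of the poles}

We use the moment argument of \cite{BMP,BH}. Let $\eta>0$, $U=M(z)^2+z$ and $V=(|M(z)|\im M(z))^{1/2}$. By linearity, we may replace the product in \eqref{eq:loop} by $U^{q-1}\bar U^q$, which is a polynomial in $M(z)$ and $M(\bar z)$. We have $|M'(z)|\leq\im M(z)/\eta$, and $|\partial_{z_j}M[z,z_j]|\leq\im M(z)/\eta^2$ for $z_j\in\{z,\bar z\}$. Therefore
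\[\E|U|^{2q}\leq C\eta^{-1}\E\big[V|U|^{2q-1}\big]+Cq\eta^{-2}\E\big[V^2|U|^{2q-2}\big].\]
H\"older's inequality, followed by $V\leq|M|$ and $|M|^2\leq|z|+|U|$, yields
\begin{equation}\label{eq:moments}
\|U\|_{2q}\leq C\sqrt q\,\|V\|_{2q}/\eta,\qquad\|M(z)\|_{4q}\leq\sqrt{|z|}+C\sqrt q/\eta.
\end{equation}
On $\mathcal D$ this gives $\|U\|_{2q}\leq C_q|z|^{1/2}/\eta$. By Markov's inequality with $q$ large and the Borel--Cantelli lemma, \eqref{eq:quad} holds almost surely with $c=0$.

Now take $z=-E+i$ with $E\geq1$. From $M^2=E+U-i$ we get $\im M\leq(|U|+1)/\sqrt E$. By \eqref{eq:moments}, the number $\lambda=\|\im M(z)\|_4$ satisfies $\lambda\leq CE^{-1/2}(E^{1/4}\lambda^{1/2}+1)$, so $\lambda\leq CE^{-1/2}$. A pole within distance $1$ of $-E$ forces $\im M(z)\geq1/2$, and hence has probability $O(E^{-2})$. Summing over integers $E$ shows that the poles are almost surely bounded below. Lemma \ref{lem:det} now gives $x_k-\ga_k\to0$ and $M=M_x$.

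\subsubsection{Integration by parts}

For $f\in C_c^\infty(\R)$ and $\tilde f$ as in \eqref{eq:ext}, we have $f=\frac1\pi\int\bar\partial\tilde f(z)v_z\dd A(z)$. Hence $\langle f\rangle=\frac1\pi\int\bar\partial\tilde f\,M\dd A$, and
\[\cL(f)=\frac1\pi\int\bar\partial\tilde f(z)\Big(-M'-\frac\be2\big(M^2-M'+z\big)\Big)\dd A(z).\]
To verify the second formula, replace $M$ by its $K$-th approximation in \eqref{eq:zeta}, use $v_z[s,t]=-v_z(s)v_z(t)$, and let $K\to\infty$. This is valid for multiple poles as well, with $\cL$ given by \eqref{eq:L}. By \eqref{eq:moments}, $\langle f\rangle$ has Gaussian tails and $\cL(f)$ has all moments.

Note that $-\partial_{z_j}M[z,z_j]=\langle v_zv_{z_j}'\rangle$. Integrating \eqref{eq:loop} against $\bar\partial\tilde f(z)\prod_j\bar\partial\tilde g_j(z_j)$ therefore gives
\begin{equation}\label{eq:ibp}
\E\Big[\cL(f)G+\sum_kf(x_k)\partial_{x_k}G\Big]=0
\end{equation}
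for every polynomial $G$ in variables $\langle g\rangle$ with $g\in C_c^\infty(\R)$.

Let $B=[-L,L]$, where $\pm L$ are almost surely not poles. This excludes only countably many $L$. Let $f$ be supported in $(-L,L)$. We may multiply $G$ by any polynomial in variables $\langle g\rangle$ with $g$ constant on $B$, and this factor is not differentiated in \eqref{eq:ibp}. These variables generate the $\sigma$-field of $y=x|_{B^c}$ and $n=x(B)$. They have Gaussian tails, so their polynomials are dense in $L^2$ of that $\sigma$-field. Thus \eqref{eq:ibp} holds conditionally on $(y,n)$.

Let $\mu$ be the conditional law on $B^n$ of the points in $B$, in random order. Let $f$ range over a countable $C^1$-dense family, and let $G$ range over monomials in $\langle g_l\rangle$, where $g_l(t)=t^l$ on $B$. We obtain, for almost every $(y,n)$,
\begin{equation}\label{eq:ibp2}
\int\Big(\sum_j\partial_{u_j}\big\{\Phi(u_j;u)\big\}+\be\sum_{j<k}\Phi[u_j,u_k;u]+\be\sum_j\Phi(u_j;u)\frac{\ze_y'(u_j)}{\ze_y(u_j)}\Big)\dd\mu=0
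\end{equation}
for $\Phi(t;u)=f(t)\phi(u)$ with $\phi$ a symmetric polynomial. The divided difference is taken in $t$. By $C^1$ approximation, \eqref{eq:ibp2} holds for every smooth $\Phi$ that is symmetric in $u$ and compactly supported in $t\in(-L,L)$.

\subsubsection{The conditional law}

First take
\[\Phi(t;u)=g(t)\sum_l\delta\,\psi\big((t-u_l)/\delta\big),\]
where $0\leq g\in C_c^\infty((-L,L))$, and $\psi\in C_c^\infty(\R)$ has $\psi(0)=0$ and $\psi'(0)=1$. The integrand of \eqref{eq:ibp2} stays bounded as $\delta\to0$. The first sum tends to $\sum_jg(u_j)(m_j-1)$, where $m_j$ is the multiplicity of $u_j$. The second has a nonnegative limit, and the third tends to zero. So $\mu$ is carried by vectors with distinct coordinates.

Next, let $u^0\in(-L,L)^n$ have distinct coordinates, and let $\phi_0$ be smooth and supported near $u^0$. Let $\phi$ be its symmetrization, and let $f$ equal $1$ near $u_j^0$ and vanish near the other coordinates. With $\rho=\rho(\cdot\mid y)$, equation \eqref{eq:ibp2} becomes $\int\rho^{-1}\partial_j(\rho\phi_0)\dd\mu=0$. Hence $\rho^{-1}\mu$ is a constant multiple of Lebesgue measure on each ordered chamber, and by symmetry the constants agree. This is condition (a) of Lemma \ref{lem:equiv}.\qed

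\end{document}
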